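\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\uu}{\mathfrak u}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\kk}{\mathfrak k}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[Unitary groups and the Ramsey--Milman phenomenon]
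{Unitary groups of $C^\ast$-algebras, almost periodicity,
and the Ramsey--Milman phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification.}
Primary: 22F10. Secondary: 22E65, 37A15, 43A07, 46L05.}

\begin{abstract}
Let $A$ be an arbitrary unital $C^\ast$-algebra, and let $\SU(A)$ be
its special unitary group with the norm topology. We prove that every
ergodic invariant measure on a compact $\SU(A)$-space has discrete
spectrum, and that this spectrum comes from the finite-dimensional
representations of $A$. It follows that a topological group containing
a dense continuous image of some $\SU(A)$ is extremely amenable if and
only if it is amenable and minimally almost periodic. Thus the
non-commutative form of a question of Glasner has a positive answer
for all such groups. For the amenable ones, Bohr recurrence implies
topological recurrence. We assume neither separability nor nuclearity,
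and no approximation by compact subgroups. Concentration of measure is
found instead in the enveloping von Neumann algebra.
\end{abstract}

\maketitle

\section{Introduction}
A topological group is {\bf amenable} if each of its continuous actions
on a non-empty compact space preserves a Radon probability measure.
It is {\bf extremely amenable} if each such action has a fixed point.
An extremely amenable group is of course amenable. It is also
{\bf minimally almost periodic}, that is, all its continuous
homomorphisms to compact groups are trivial. One would like to know
when these two necessary conditions are sufficient. Glasner \cite{Gl}
raised the question for monothetic groups, and it reappears among the
closing problems of Pestov's paper \cite{P1}. Some restriction on the
group is needed, since the infinite symmetric group satisfies both
conditions and is not extremely amenable (see \cite{P1}).

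Many of the basic examples of extremely amenable groups come from
operator algebras:
\begin{list}{$\bullet$}{}
\item the unitary group of $\ell^2$ with the strong topology
(Gromov and Milman \cite{GM}),
\item the groups $L_0([0,1],\SU(n))$ of measurable maps
(see \cite{Gl,P1}),
\item the unitary groups of infinite-dimensional injective factors
with the strong topology (Giordano and Pestov \cite{GP}).
\end{list}
These are L\'evy groups: they are approximated from within by compact
subgroups whose Haar measures concentrate. Glasner, Tsirelson and
Weiss \cite{GTW} showed that for a L\'evy group every invariant
probability measure is carried by the fixed points. That property was
studied for its own sake in \cite{P2}; see also \cite{HS}. Extreme
amenability without the L\'evy property was recently established for
the trace-class special unitary group \cite{CSUY}.

The method of L\'evy groups depends on a supply of compact subgroups,
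which the unitary group of a general $C^\ast$-algebra does not offer.
The algebra need not even contain a non-trivial projection.

In this article we show that no such supply is needed. To a unital
$C^\ast$-algebra $A$ one attaches the closed normal subgroup $\SU(A)$
of the unitary group generated by the exponentials of commutators.
Our main result (Theorem \ref{main}) says that, for every ergodic
invariant measure on a compact $\SU(A)$-space, the action on $L^2$
factors through the compact group $\prod_\rho\SU(\dim\rho)$, where
$\rho$ runs over the finite-dimensional irreducible representations
of $A$.

As a consequence, the two necessary conditions above are sufficient
for every topological group containing a dense continuous image of
some $\SU(A)$ (Theorem \ref{glasner}). This class includes the
examples listed, loop groups, the identity components of the unitary
groups of all traceless $C^\ast$-algebras, and many groups of
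approximately inner automorphisms. For an amenable group in the class,
return sets in minimal flows are Bohr neighbourhoods of the identity
(Corollary \ref{bohr}). The theorem also applies to non-amenable
groups. For instance, if $\U(\ell^2)$ with the {\it norm} topology
preserves a probability measure on a compact space, then it has a
fixed point there (Corollary \ref{nofd} and Lemma \ref{traces}).

The proof has two parts. First, the continuity of the action on the
compact space provides many functions with uniformly bounded
derivatives. A Pietsch-type domination argument, familiar from the
non-commutative Grothendieck inequality \cite{Pi}, shows that each of
them is controlled in $L^2$ by a single state of $A$. The
representation on $L^2$ therefore extends locally to the von Neumann
algebra $A^{\ast\ast}$, where compact subgroups are plentiful.
Second, we use these subgroups. On large matrix algebras the
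curvature estimate of Gromov and Milman applies. On the finite type I
part there is no concentration in the operator norm, and we use
instead the hypercontractive method of Kahn, Kalai and Linial
\cite{KKL}.

Our method is non-commutative, and it does not decide Glasner's
original question about monothetic groups.

\section{Invariant measures for special unitary groups}

\subsection{}
Let $A$ be a unital $C^\ast$-algebra. We write $\U(A)$ for its unitary
group with the norm topology, $\U_0(A)$ for the identity component,
and $\uu(A)$ for the real Lie algebra of skew-adjoint elements. Let
$\su(A)$ be the norm closed real linear span of the commutators
$[a,b]$ with $a,b\in\uu(A)$. The {\bf special unitary group} $\SU(A)$
is the closed subgroup of $\U(A)$ generated by $\exp\su(A)$.

Let $\rho$ run over the finite-dimensional irreducible representations
of $A$, one from each equivalence class, and put
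\[
K_A=\prod_\rho\SU(\dim\rho),\qquad
j\colon\SU(A)\to K_A,\quad j(g)=(\rho(g))_\rho .
\]
Then $K_A$ is a compact group and $j$ is a continuous homomorphism.

Compact spaces are Hausdorff, actions are jointly continuous, and
measures on compact spaces are Radon probability measures. If a group
acts on a compact space $Z$ and preserves a measure $\mu$, its
{\bf Koopman representation} on the real Hilbert space $L^2(\mu)$ is
given by $\kappa(g)f=f\circ g^{-1}$. It is strongly continuous,
because $C(Z)$ is dense in $L^2(\mu)$. We call $\mu$ {\bf ergodic} if
the only vectors fixed by $\kappa$ are the constants. Extreme points
of the set of invariant measures are ergodic.

\begin{thm}\label{main}
Let $A$ be a unital $C^\ast$-algebra, let $\SU(A)$ act on a compact
space $Z$, and let $\mu$ be an ergodic invariant measure. Then there
is a strongly continuous orthogonal representation $\tilde\kappa$ of
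$K_A$ on $L^2(\mu)$ such that $\kappa=\tilde\kappa\circ j$.
\end{thm}

\begin{remarks}
1. The statement is about actions on points. For actions on measure
algebras it fails, as the Gaussian action of $\U(\ell^2)$ shows;
compare \cite{GTW}.
\par
2. The group $\U_0(A)$ may have ergodic measures with continuous
spectrum. For $A=C[0,1]$, the total change of argument maps $\U_0(A)$
onto $\R$, and $\R$ has weakly mixing flows.
\end{remarks}

The proof is completed in Section \ref{proof}. Until then, $A$, $Z$
and $\mu$ are fixed.

\subsection{}
Denote by $\LL$ the set of all real $u\in L^\infty(\mu)$ such that
\[
\norm{\kappa(g)u-u}_\infty\leq\norm{g-1}
\quad\mbox{for all } g\in\SU(A).
\]

\begin{lemma}\label{dense}
The linear span of $\LL$ is dense in $L^2(\mu)$.
\end{lemma}

\begin{proof}
Let $f\colon Z\to[0,1]$ be continuous, and put
\[
f_n(z)=\inf_{g\in\SU(A)}\bigl(f(gz)+n\norm{g-1}\bigr).
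\]
This function is upper semicontinuous, hence Borel. For $h\in\SU(A)$
one has $f_n(hz)=\inf_g(f(gz)+n\norm{g-h})$, so $f_n/n\in\LL$. Only
elements with $\norm{g-1}\leq1/n$ matter in the infimum. By continuity
of the action and compactness of $Z$, the functions $f_n$ converge
uniformly to $f$.
\end{proof}

\subsection{}
Let $\hh$ be a norm closed Lie algebra of skew-adjoint elements in a
unital $C^\ast$-algebra. Put
\[
W_r(\hh)=\{e^a : a\in\hh,\ \norm a\leq r\},\qquad \delta=1/100 .
\]
The Baker--Campbell--Hausdorff series for $\log(e^ae^b)$ has its
homogeneous terms in $\hh$, and the sum of their norms is at most
$-\log(2-e^{\norm a+\norm b})$. Hence
\begin{equation}\label{bch}
W_r(\hh)W_r(\hh)\subseteq W_{3r}(\hh)\quad\mbox{for } r\leq3\delta .
\end{equation}

An operator on $L^2(\mu)$ is called {\bf Markov} if it preserves
positivity and fixes the constants. Such an operator is a contraction
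on $L^\infty(\mu)$.

\begin{defin}
A {\bf local representation} of $\hh$ is a map $\sigma$ from
$W_{3\delta}(\hh)$ to the Markov isometries of $L^2(\mu)$ which is
continuous from the norm topology to the strong topology and satisfies
$\sigma(1)=1$ and $\sigma(ww')=\sigma(w)\sigma(w')$ for
$w,w'\in W_\delta(\hh)$.
\end{defin}

For $a\in\hh$, the map $t\mapsto\sigma(e^{ta})$, considered for
$\norm{ta}\leq\delta$, extends to a strongly continuous one-parameter
orthogonal group. We denote its generator by $\partial_a$.

\begin{lemma}\label{deriv}
Let $\sigma$ be a local representation of $\hh$. Suppose that
$u\in L^\infty(\mu)$ satisfies
$\norm{\sigma(e^a)u-u}_\infty\leq\norm a$ for $\norm a\leq3\delta$.
Then $u$ is in the domain of every $\partial_a$, the map
$a\mapsto\partial_au$ is linear, and
$\norm{\partial_au}_\infty\leq\norm a$.
\end{lemma}

\begin{proof}
The difference quotients $(\sigma(e^{ta})u-u)/t$ are bounded by
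$\norm a$ in $L^\infty$, hence in $L^2$. By the spectral theorem they
converge in $L^2$, and the limit obeys the same $L^\infty$ bound.
Homogeneity in $a$ is clear. For small $t$ we have
$e^{t(a+b)}=e^{ta}e^{tb}e^{c(t)}$, with $c(t)\in\hh$ and
$\norm{c(t)}=O(t^2)$. Therefore
\begin{align*}
\sigma(e^{t(a+b)})u-u={}&
\sigma(e^{ta})\sigma(e^{tb})\bigl(\sigma(e^{c(t)})u-u\bigr)\\
&+\sigma(e^{ta})\bigl(\sigma(e^{tb})u-u\bigr)
+\bigl(\sigma(e^{ta})u-u\bigr).
\end{align*}
Divide by $t$ and let $t\to0$.
\end{proof}

The restriction of $\kappa$ is a local representation of $\su(A)$, and
the lemma applies to every $u\in\LL$. For a state $\varphi$, write
$\norm x_\varphi=\varphi(x^\ast x)^{1/2}$. This seminorm is unchanged
when $x$ is multiplied on the left by a unitary.

\begin{lemma}\label{state}
For every $u\in\LL$ there is a state $\varphi=\varphi_u$ of $A$ such
that
\[
\norm{\kappa(g)u-\kappa(h)u}_2\leq2\norm{g-h}_\varphi
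\quad\mbox{for all } g,h\in W_{3\delta}(\su(A)).
\]
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_n\in\su(A)$. For each unit vector $\lambda\in\R^n$ we
have, almost everywhere,
\[
\Bigl|\sum_i\lambda_i\partial_{a_i}u\Bigr|
\leq\Bigl\|\sum_i\lambda_ia_i\Bigr\|
\leq\Bigl\|\sum_ia_i^\ast a_i\Bigr\|^{1/2}.
\]
Take the supremum over a countable dense set of vectors $\lambda$,
then square and integrate. This gives
$\sum_i\norm{\partial_{a_i}u}_2^2\leq\norm{\sum_ia_i^\ast a_i}$.

The functions
\[
\psi\mapsto\sum_i\bigl(\psi(a_i^\ast a_i)
-\norm{\partial_{a_i}u}_2^2\bigr)
\]
thus form a convex cone of continuous functions on the state space of
$A$, each with non-negative maximum. Separate this cone from the open
cone of strictly negative continuous functions. We obtain a
probability measure on the state space against which every function
of the first cone has non-negative integral. Its barycentre $\varphi$
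satisfies $\norm{\partial_au}_2\leq\norm a_\varphi$ for all
$a\in\su(A)$.

By (\ref{bch}), $h^{-1}g=e^c$ with $c\in\su(A)$ and $\norm c\leq1$.
Since $\abs s\leq2\abs{e^{is}-1}$ for $\abs s\leq1$, we get
\begin{align*}
\norm{\kappa(g)u-\kappa(h)u}_2&=\norm{\kappa(e^c)u-u}_2
\leq\norm{\partial_cu}_2\\
&\leq\norm c_\varphi\leq2\norm{e^c-1}_\varphi=2\norm{g-h}_\varphi .
\qedhere
\end{align*}
\end{proof}

\section{Passing to the enveloping von Neumann algebra}

\subsection{}
Let $M=A^{\ast\ast}$. The facts about von Neumann algebras used below
can be found in \cite{Ta}, Chapters II, III and V. The states of $A$
are the normal states of $M$, and the seminorms $\norm\cdot_\varphi$
define the ultrastrong topology. On bounded sets, multiplication and
the exponential are ultrastrongly continuous. A convex set has the
same closure in the ultrastrong and the ultraweak topologies.

Let $\mm$ be the ultraweak closure of $\su(A)$. Multiplication is
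separately ultraweakly continuous, so $\mm$ is the ultraweakly closed
span of the commutators of elements of $\uu(M)$. In particular $\mm$
is a Lie algebra, and $p\mm\subseteq\mm$ for every central projection
$p$. As a Banach space $\mm$ is the bidual of $\su(A)$. By Goldstine's
theorem and convexity, each $x\in\mm$ is an ultrastrong limit of
elements of $\su(A)$ of norm at most $\norm x$. Consequently
$W_r(\su(A))$ is ultrastrongly dense in $W_r(\mm)$.

\begin{prop}\label{extend}
The restriction of $\kappa$ to $W_{3\delta}(\su(A))$ extends to a
local representation $\sigma$ of $\mm$, continuous from the
ultrastrong topology to the strong topology. For $u\in\LL$, the map
$x\mapsto\partial_xu$ is defined and linear on $\mm$, and
\begin{equation}\label{bounds}
\norm{\partial_xu}_\infty\leq\norm x,\qquad
\norm{\partial_xu}_2\leq2\norm x_{\varphi_u}.
\end{equation}
\end{prop}

\begin{proof}
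Let $w\in W_{3\delta}(\mm)$, and choose
$g_\alpha\in W_{3\delta}(\su(A))$ converging ultrastrongly to $w$. By
Lemmas \ref{dense} and \ref{state}, the operators $\kappa(g_\alpha)$
converge strongly to an operator $\sigma(w)$ which does not depend on
the net. It is a Markov isometry, and
\begin{equation}\label{modulus}
\norm{\sigma(w)u-\sigma(w')u}_2\leq2\norm{w-w'}_{\varphi_u}
\quad\mbox{for } u\in\LL .
\end{equation}
This gives the continuity of $\sigma$.

If $w,w'\in W_\delta(\mm)$, approximate them by
$g_\alpha,g'_\alpha\in W_\delta(\su(A))$. By (\ref{bch}), the products
$g_\alpha g'_\alpha$ lie in $W_{3\delta}(\su(A))$ and converge to
$ww'\in W_{3\delta}(\mm)$. Hence $\sigma(ww')=\sigma(w)\sigma(w')$.

Balls of $L^\infty$ are closed in $L^2$. Approximating $x$ without
increasing its norm, we obtain
$\norm{\sigma(e^x)u-u}_\infty\leq\norm x$ for $\norm x\leq3\delta$.
Now Lemma \ref{deriv} gives linearity and the first bound in
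(\ref{bounds}). The second follows by differentiating
(\ref{modulus}).
\end{proof}

Put
\[
\nn=\{x\in\mm:\partial_xu=0\mbox{ for all }u\in\LL\}.
\]
By (\ref{bounds}), this subspace is ultrastrongly closed, hence
ultraweakly closed. By Lemma \ref{dense}, $\sigma(e^x)=1$ whenever
$x\in\nn$ and $\norm x\leq\delta$.

\subsection{}\label{compact}
Let $B\cong\bigoplus_{i\in I}M_{n_i}(\C)$, with all $n_i\geq2$, be a
finite-dimensional $\ast$-subalgebra of $M$. Its unit $1_B$ may differ
from $1$. The compact group $K(B)=\prod_i\SU(n_i)$ embeds in $\U(M)$
by $k\mapsto k+1-1_B$, and its Lie algebra $\kk(B)$ lies in $\mm$.

Since $K(B)$ is connected and simply connected, the restriction of
$\sigma$ to a neighbourhood of the identity in $K(B)$ extends uniquely
to a continuous representation $\sigma_B$ of $K(B)$ by orthogonal
Markov operators. One has $\sigma_B(e^x)=\sigma(e^x)$ for
$x\in\kk(B)$ with $\norm x\leq\delta$. If $B\subseteq B'$, then
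$K(B)\subseteq K(B')$ and $\sigma_{B'}$ extends $\sigma_B$. We write
\[
E_B=\int_{K(B)}\sigma_B(k)\,dk
\]
for the orthogonal projection onto the vectors fixed by $K(B)$.

\section{Concentration and influences on products of unitary groups}

Let $K=\prod_{i\in I}\SU(n_i)$, where $I$ is finite and all
$n_i\geq2$. Give each factor the bi-invariant Riemannian metric
$\mathrm{tr}(x^\ast y)$, and give $K$ the product metric and the
normalized Haar measure. The Ricci curvature of $\SU(n)$ is $n/2$, so
that of $K$ is at least $1$. We need two classical consequences (see
\cite{BGL}, Chapters 4 and 5). By Lichnerowicz's inequality, the
non-zero eigenvalues of $-\Delta$ on $\SU(n)$ are at least $n/2$. By
the theorems of Bakry--\'Emery and Gross, the heat semigroup of $K$ is
hypercontractive:
\begin{equation}\label{hyper}
\norm{e^{t\Delta}F}_{L^2(K)}\leq\norm F_{L^q(K)},
\qquad q=1+e^{-2t}.
\end{equation}

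Let $\sigma$ be a continuous representation of $K$ by orthogonal
Markov operators on $L^2(\mu)$. For $J\subseteq I$, let $E_J$ be the
average of $\sigma$ over the factors indexed by $J$. If $u$ is in the
domain of all the generators, put
\[
\abs{\nabla_iu}=\Bigl(\sum_{x\in X_i}\abs{\partial_xu}^2\Bigr)^{1/2},
\]
where $X_i$ is an orthonormal basis of the Lie algebra of the $i$-th
factor.

Part (a) of the next lemma is the $L^2$ form of the concentration used
in \cite{GM}. Part (b) adapts the argument of \cite{KKL}, as developed
in \cite{Tal,Fr,CL,Au}. Austin's paper \cite{Au}, on Lipschitz
functions for the supremum metric, is the closest to our setting.

\begin{lemma}\label{kkl}
Suppose that $\sum_{i\in I}\abs{\nabla_iu}\leq1$ almost everywhere.
\begin{enumerate}
\item[(a)] $\norm{u-E_Iu}_2^2\leq2/\min_in_i$.
\item[(b)] For non-empty $J\subseteq I$, $t>0$ and $\theta=\tanh t$,
\[
\norm{u-E_Ju}_2\leq\sqrt t+
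\Bigl(\int\max_{i\in J}\bigl(E_I\abs{\nabla_iu}\bigr)^\theta\,
d\mu\Bigr)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g_i=\abs{\nabla_iu}$, so that $\sum_i\norm{g_i}_2^2\leq1$.
Decompose the complexification of $L^2(\mu)$ into isotypic components
for $K$, and let $u=\sum_\tau u_\tau$ accordingly. On the component
$\tau$, the operator $-\sum_{x\in X_i}\partial_x^2$ is a scalar
$\lambda_i(\tau)$. This scalar is zero if the $i$-th factor acts
trivially, and is at least $n_i/2\geq1$ otherwise. The isotypic
projections commute with the generators, so
\begin{equation}\label{casimir}
\norm{g_i}_2^2=\sum_\tau\lambda_i(\tau)\norm{u_\tau}_2^2 .
\end{equation}
Summing over $i$ proves (a).

Let $p_t$ be the heat kernel of $K$, and put
$P_t=\int_Kp_t(k)\sigma(k)\,dk$. This Markov operator multiplies
$u_\tau$ by $\exp(-t\sum_i\lambda_i(\tau))$. Since
$(1-e^{-s})^2\leq s$ for $s\geq0$, we have
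\begin{equation}\label{first}
\norm{u-P_tu}_2^2\leq t .
\end{equation}
Since $P_t$ commutes with the generators and preserves positivity,
$\abs{\nabla_iP_tu}\leq P_tg_i$. Applying (\ref{casimir}) to $P_tu$,
we obtain
\begin{equation}\label{second}
\norm{(1-E_J)P_tu}_2^2\leq\sum_{i\in J}\norm{P_tg_i}_2^2 .
\end{equation}

Fix $i$, and choose a jointly measurable version of
$F_z(k)=(\sigma(k)g_i)(z)$ with values in $[0,1]$. For almost all
$(k,z)$ we have $(\sigma(k)P_tg_i)(z)=(e^{t\Delta}F_z)(k)$. Using
(\ref{hyper}), the inequality $F_z^q\leq F_z$, and the identity
$2/q=1+\theta$, we find
\begin{align*}
\norm{P_tg_i}_2^2&=\int\norm{e^{t\Delta}F_z}_{L^2(K)}^2\,d\mu(z)\\
&\leq\int\norm{F_z}_{L^1(K)}^{2/q}\,d\mu(z)
=\int(E_Ig_i)^{1+\theta}\,d\mu .
\end{align*}
As $\sum_iE_Ig_i\leq1$, the right-hand side of (\ref{second}) is at
most $\int\max_{i\in J}(E_Ig_i)^\theta\,d\mu$. The operator $1-E_J$ is
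a contraction, so this and (\ref{first}) give (b).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The finite type I part of $M$ has the form
$\prod_{n\geq1}M_n(\mathcal Z_n)$, where the $\mathcal Z_n$ are
abelian von Neumann algebras. We fix such an identification. Write
\[
1=z_\infty+z_d+z_a
\]
as a sum of central projections, where $1-z_\infty$ is the unit of the
finite type I part and $z_a$ is the sum of the minimal central
projections below $1-z_\infty$. We shall show that $z_\infty\mm$ and
$z_d\mm$ lie in $\nn$, and that $z_a\mm$ gives the representation of
$K_A$.

\subsection{The part without finite type I summands}\label{infinite}
Suppose $N=z_\infty M$ is non-zero. In a von Neumann algebra without
finite type I summands, the unit is a sum of two equivalent
projections. Hence $N\cong M_2(\C)\otimes N_1$, and $N_1$ again has no
finite type I summand. Iterating, we see that any unital copy $B_1$ of
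$M_2(\C)$ in $N$ begins an increasing sequence of subalgebras
$B_k\cong M_{2^k}(\C)$.

Let $u\in\LL$. The operator norm is at most the Hilbert--Schmidt norm,
so by (\ref{bounds}) the gradient of $u$ for the group $K(B_k)$ has
length at most $1$ almost everywhere. By Lemma \ref{kkl}(a),
\[
\norm{u-E_{B_1}u}_2^2\leq\norm{u-E_{B_k}u}_2^2\leq2^{1-k}
\]
for every $k$. Therefore $\kk(B_1)\subseteq\nn$.

Let $\mathfrak s\subseteq\nn$ be the ultraweakly closed span of all
these algebras $\kk(B_1)$. It is invariant under conjugation by
$\U(N)$, so $[\mathfrak s,\uu(N)]\subseteq\mathfrak s$. Let $s_0=1$,
and let $s_1,s_2,s_3$ be the Pauli matrices. For $y,y'\in\uu(N_1)$ one
has
\[
[is_1\otimes1,s_2\otimes y]=-2s_3\otimes y,\qquad
[s_1\otimes y,s_1\otimes y']=s_0\otimes[y,y'].
\]
The first identity and its cyclic permutations show that
$s_k\otimes y\in\mathfrak s$ for $k=1,2,3$. The second then shows that
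$s_0\otimes[y,y']\in\mathfrak s$.

Every element of $\uu(N)$ has the form $\sum_{k=0}^3s_k\otimes y_k$
with $y_k\in\uu(N_1)$. The $s_0$-component of the commutator of two
such elements is $\sum_k[y_k,y'_k]$. So $\mathfrak s$ contains all
commutators of elements of $\uu(N)$, and $z_\infty\mm\subseteq\nn$.

\subsection{Using ergodicity}\label{boxes}
By a {\bf box} we mean an algebra
\[
B=\bigoplus_{i\in I}M_{n_i}(\C)p_i ,
\]
where $I$ is finite, $n_i\geq2$, and the $p_i\in\mathcal Z_{n_i}$ are
pairwise orthogonal non-zero projections. The zero algebra counts as a
box. Boxes are directed by inclusion.

Every $x\in(1-z_\infty)\mm$ is an ultrastrong limit of elements of
$\bigcup_B\kk(B)$ of norm at most $\norm x$. Indeed, the trace
$M_n(\mathcal Z_n)\to\mathcal Z_n$ is ultraweakly continuous and
vanishes on commutators. So the $n$-th component of $x$ is a
continuous $\su(n)$-valued function on the totally disconnected
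spectrum of $\mathcal Z_n$. Keep finitely many components, and
approximate each uniformly by locally constant functions with values
in its range.

Suppose that $f\in L^2(\mu)$ is fixed by $K(B)$ for every box $B$. By
ultrastrong continuity, $f$ is fixed by $\sigma(e^x)$ for all
$x\in(1-z_\infty)\mm$ with $\norm x\leq\delta$. For $a\in\su(A)$ with
$\norm a\leq\delta$, Subsection \ref{infinite} gives
$\kappa(e^a)=\sigma(e^{(1-z_\infty)a})$. Thus $f$ is fixed by
$\SU(A)$, and so it is constant. The projections $E_B$ form a
decreasing net, and we conclude that
\begin{equation}\label{ergodic}
\lim_BE_Bf=\int f\,d\mu\quad\mbox{in } L^2(\mu),
\mbox{ for every } f\in L^2(\mu).
\end{equation}

\subsection{The part with diffuse centre}\label{diffuse}
Suppose $z_d\neq0$, and fix $u\in\LL$. For a central projection $p$ of
$M$ define
\[
m(p)=\sup\{\partial_xu : x\in p\mm,\ \norm x\leq1\},\qquad
\nu(p)=\int m(p)\,d\mu ,
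\]
the supremum being taken in the lattice $L^\infty(\mu)$. By
(\ref{bounds}), $0\leq m(p)\leq1$. If $p$ and $q$ are orthogonal, the
unit ball of $(p+q)\mm$ is the sum of the unit balls of $p\mm$ and
$q\mm$. Hence $m(p+q)=m(p)+m(q)$.

Moreover, $\nu$ is completely additive. To see this, let
$p_\alpha\uparrow p$. The increasing net $m(p_\alpha)$ converges in
$L^2$ to its supremum $m'\leq m(p)$. For $x$ in the unit ball of
$p\mm$ we have $\partial_{p_\alpha x}u\leq m'$, and
$\partial_{p_\alpha x}u\to\partial_xu$ in $L^2$ by (\ref{bounds}).
Thus $m'=m(p)$.

Let $t,\eta>0$. There is no minimal central projection below $z_d$, so
each non-zero central projection below $z_d$ dominates a non-zero one
with $\nu\leq\eta$. By exhaustion and complete additivity, there is a
finite decomposition
\[
z_d=q_1+\dots+q_r,\qquad \nu(q_l)\leq\eta ,
\]
into central projections.

Consider the boxes $B$ in which every $p_i$ lies below $z_a$ or below
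some $q_l$. They are cofinal. For the group $K(B)$ we have
$\abs{\nabla_iu}\leq m(p_i)$, again because the operator norm is at
most the Hilbert--Schmidt norm. Hence
$\sum_i\abs{\nabla_iu}\leq m(1)\leq1$. Apply Lemma \ref{kkl}(b) with
$J=\{i:p_i\leq z_d\}$ to get
\[
\norm{u-E_{z_dB}u}_2\leq\sqrt t+
\Bigl(\int\max_{l\leq r}\bigl(E_Bm(q_l)\bigr)^\theta\,
d\mu\Bigr)^{1/2}.
\]
(If $J$ is empty, the left-hand side is zero.) By (\ref{ergodic}),
$E_Bm(q_l)\to\nu(q_l)$ in $L^2$ for each $l$. The left-hand side is
non-decreasing in $B$, so for every box $B$ it is at most
$\sqrt t+\eta^{\theta/2}$. Let $\eta\to0$, and then $t\to0$. We
conclude that $u$ is fixed by $K(z_dB)$.

Thus $\kk(z_dB)\subseteq\nn$ for every box $B$. The approximation in
Subsection \ref{boxes} now gives $z_d\mm\subseteq\nn$.

\subsection{The atoms}
The minimal central projections $p_\rho\leq z_a$ correspond to the
finite-dimensional irreducible representations $\rho$ of $A$, and the
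map $a\mapsto p_\rho a$ may be identified with $\rho$. For a finite
set $F$ of such representations, put
$K_F=\prod_{\rho\in F}\SU(\dim\rho)$ and
$p_F=\sum_{\rho\in F}p_\rho$. By Subsection \ref{compact}, the groups
$K_F$ have compatible representations on $L^2(\mu)$. These define a
representation $\tilde\kappa$ of the dense subgroup $\bigcup_FK_F$ of
$K_A$.

We check that it is continuous for the product topology. Given
$u\in\LL$ and $\e>0$, choose a finite set $F_0$ with
$\varphi_u(z_a-p_{F_0})\leq\e^2$. Let $k\in K_F$ have trivial
coordinates in $F_0$. Every matrix in $\SU(n)$ has a logarithm in
$\su(n)$ of norm at most $2\pi$. So $k=e^x$, where $x$ lies in the Lie
algebra of $K_{F\setminus F_0}$ and $\norm x\leq2\pi$. By
(\ref{bounds}),
\[
\norm{\tilde\kappa(k)u-u}_2\leq\norm{\partial_xu}_2
\leq2\norm x_{\varphi_u}\leq4\pi\e .
\]
Together with continuity on $K_{F_0}$ and Lemma \ref{dense}, this
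proves continuity at the identity. The orthogonal group with the
strong topology is complete in its two-sided uniformity, so
$\tilde\kappa$ extends to a continuous representation of $K_A$.

Finally, let $a\in\su(A)$ with $\norm a\leq\delta$. By Subsections
\ref{infinite} and \ref{diffuse}, $(1-z_a)a\in\nn$. Therefore
\[
\kappa(e^a)=\sigma(e^{z_aa})=\lim_F\sigma(e^{p_Fa})
=\tilde\kappa(j(e^a)).
\]
These exponentials generate a dense subgroup of $\SU(A)$, and hence
$\kappa=\tilde\kappa\circ j$. \qed

\section{Applications}

\subsection{Extreme amenability}

\begin{defin}
A topological group $H$ is {\bf of unitary type} if, for some unital
$C^\ast$-algebra $A$, there is a continuous homomorphism $\SU(A)\to H$
with dense image.
\end{defin}

An ergodic measure for such an $H$ is also ergodic for $\SU(A)$. So
Theorem \ref{main} has the following consequence.

\begin{corol}\label{discrete}
Let a group $H$ of unitary type act on a compact space with an ergodic
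invariant measure. Then the strong closure of $\kappa(H)$ is a compact
group. \qed
\end{corol}

\begin{thm}\label{glasner}
For a group $H$ of unitary type, the following are equivalent.
\begin{enumerate}
\item[(i)] $H$ is minimally almost periodic.
\item[(ii)] Every invariant measure on a compact $H$-space is carried
by the set of fixed points.
\end{enumerate}
In particular, $H$ is extremely amenable if and only if it is amenable
and minimally almost periodic.
\end{thm}

\begin{proof}
(i) $\Rightarrow$ (ii): let $\mu$ be ergodic. By Corollary
\ref{discrete} and (i), $\kappa$ is trivial. So for every continuous
$f$ and every $g\in H$, the functions $f\circ g$ and $f$ agree on the
support of $\mu$. Hence the support consists of fixed points. The set
of fixed points is closed, so the statement for all invariant measures
follows from the Krein--Milman theorem.

(ii) $\Rightarrow$ (i): given a continuous homomorphism to a compact
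group, apply (ii) to the translation action and the Haar measure.
\end{proof}

For the group $\SU(A)$ itself, condition (i) can be read off the
algebra.

\begin{corol}\label{nofd}
The following are equivalent for a unital $C^\ast$-algebra $A$.
\begin{enumerate}
\item[(i)] $A$ has no irreducible representation of finite dimension
greater than one.
\item[(ii)] Every invariant measure on a compact $\SU(A)$-space is
carried by the set of fixed points.
\end{enumerate}
If they hold, then every amenable group containing a dense continuous
image of $\SU(A)$ is extremely amenable. If in addition $\U_0(A)$ is
amenable, then $\SU(A)$ acts trivially on every minimal
$\U_0(A)$-flow.
\end{corol}

\begin{proof}
Under (i) the group $K_A$ is trivial, and (ii) follows from Theorem
\ref{main} as in the preceding proof. If (i) fails, then $\SU(A)$ maps
onto some $\SU(n)$ with $n\geq2$, so (ii) fails. The remaining claims
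follow from (ii), since an invariant measure on a minimal flow has
full support.
\end{proof}

\begin{remark}
A Borel action of a Polish group on a standard Borel space embeds in a
continuous action on a compact metrizable space (\cite{BK}, Theorem
2.6.6). So for a Polish group satisfying the conditions of Theorem
\ref{glasner}, every Borel action preserving a probability measure is
trivial almost everywhere. This is the conclusion obtained in
\cite{GTW} for L\'evy groups.
\end{remark}

\subsection{Unitary groups and automorphism groups}
The following standard observation identifies many groups of unitary
type.

\begin{lemma}\label{traces}
If $A$ has no tracial state, then $\SU(A)=\U_0(A)$. If $A$ has exactly
one tracial state $\tau$, then $\U_0(A)=\T\cdot\SU(A)$. If moreover
$\tau$ takes infinitely many values on projections, then
$\SU(A)=\U_0(A)$.
\end{lemma}

\begin{proof}
By the Baker--Campbell--Hausdorff formula, $a\mapsto e^a\SU(A)$ is a
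homomorphism from the additive group $\uu(A)$ onto $\U_0(A)/\SU(A)$.
It vanishes on $\su(A)$. A bounded self-adjoint functional vanishing
on commutators is a difference of positive tracial functionals, by
uniqueness of the Jordan decomposition. By the Hahn--Banach theorem,
$\su(A)=\uu(A)$ in the first case and $\su(A)=\uu(A)\cap\ker\tau$ in
the second. This proves the first two claims.

For a projection $p$ we have $e^{2\pi ip}=1$ and
$2\pi i(p-\tau(p))\in\su(A)$, so $e^{2\pi i\tau(p)}\in\SU(A)$. The
last claim follows, since $\T$ has no proper infinite closed subgroup.
\end{proof}

Thus the unitary group of every infinite-dimensional factor is of
unitary type, in the norm topology and in any coarser group topology.

\begin{corol}
Let $A$ be a unital $C^\ast$-algebra with at most one tracial state
and no finite-dimensional representations. Let $H$ be either
$\U_0(A)/\T$, or the closure of $\mathrm{Ad}\,\U_0(A)$ in the
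automorphism group of $A$ with the point-norm topology. If $H$ is
amenable, then it is extremely amenable. \qed
\end{corol}

\begin{example}\label{loops}
The group $\SU(M_n(C(\T)))$ is the loop group $C(\T,\SU(n))$, which is
amenable by a theorem of Malliavin and Malliavin \cite{MM}. Let $A$ be
a unital inductive limit of finite direct sums of matrix algebras over
$C(\T)$. Then $\SU(A)$ is the closure of an increasing union of images
of products of loop groups, so it is amenable. By Corollary
\ref{nofd}, it is extremely amenable if $A$ has no finite-dimensional
representations.

The irrational rotation algebras $A_\theta$ are simple algebras of
this form \cite{EE}. Each has a unique tracial state, which takes
infinitely many values on projections \cite{Ri}. So $\U_0(A_\theta)$
is extremely amenable in the norm topology.
\end{example}

\subsection{Recurrence}
For the integers, Glasner's question is closely tied to Katznelson's,
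which asks whether every set of Bohr recurrence is a set of
topological recurrence. Theorem \ref{main} answers the corresponding
question for amenable groups of unitary type, including those with
many compact quotients, such as the loop groups of Example
\ref{loops}. Recall that the {\bf Bohr topology} of a group is the one
induced by its continuous homomorphisms to compact groups.

\begin{corol}\label{bohr}
Let an amenable group $H$ of unitary type act minimally on a compact
space, and let $V$ be a non-empty open subset. Then
$\{g\in H: gV\cap V\neq\emptyset\}$ is a neighbourhood of the identity
in the Bohr topology.
\end{corol}

\begin{proof}
Choose an ergodic invariant measure $\mu$. By minimality, $\mu(V)>0$.
The function
$g\mapsto\mu(gV\cap V)=\langle\kappa(g)1_V,1_V\rangle$ is positive at
the identity, and it is Bohr continuous by Corollary \ref{discrete}.
\end{proof}

\section{Concluding remarks}
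For groups of unitary type, Theorem \ref{glasner} reduces the
Ramsey--Milman phenomenon to the existence of an invariant mean and
the absence of compact quotients. We have not decided which of these
groups are amenable. For unitary groups with the norm topology, a
conjectural answer is proposed in \cite{AST}.

Proposition \ref{extend} uses little about $\su(A)$, and its proof
works for any norm closed Lie algebra of skew-adjoint operators. The
structure theory of von Neumann algebras enters only in Section
\ref{proof}. It would be interesting to know whether Theorem
\ref{glasner} holds for dense images of every topologically perfect
connected Banach--Lie group with a compatible bi-invariant metric.

The other question about fixed points at the end of \cite{P1} concerns
the isometry groups of separable Banach spaces with a transitive norm.
Our argument does not reach it, because we have no way of producing
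one-parameter groups of isometries in such a space.

\end{document}
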